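\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\def\eps{\epsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\CP{{\mathbb C}{\mathbb P}}
\def\p{\partial}
\def\vt{\vartheta}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\Ho}{\operatorname{H}}

\begin{document}

\title[Approximate Identities and Pseudo-rotations]{On Approximate
Identities and Hamiltonian Pseudo-rotations}
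\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that on a closed monotone symplectic manifold the spectral norms
of all iterates of a Hamiltonian diffeomorphism are bounded from below
by a fixed positive multiple of its boundary depth. Thus a map whose
iterates accumulate at the identity, in the spectral norm or in Hofer's
metric, is homologically a pseudo-rotation. As an application, we show
that the iterates of a Hamiltonian diffeomorphism of the two-sphere
accumulate at the identity in the spectral norm if and only if the map
has finite order or exactly two periodic points.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

In this paper we study \emph{approximate identities}: Hamiltonian
diffeomorphisms $\varphi$ such that $\gamma(\varphi^{k_i})\to 0$ for
some sequence $k_i\to\infty$, where $\gamma$ is the spectral norm of
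\cite{Oh,Sc,Vi}. We prove that on a closed monotone symplectic manifold
no iterate of such a map has a finite bar in its barcode (Theorem
\ref{thm:main}). In particular, among the strongly non-degenerate maps
of $\CP^n$ the approximate identities are exactly the pseudo-rotations.
On $S^2$ we describe all approximate identities, with no non-degeneracy
condition (Theorem \ref{thm:sphere}).

To explain the context, let us begin with the examples. Every element of
a torus acting in a Hamiltonian way is an approximate identity. Less
obviously, by a theorem of Ginzburg and G\"urel, so is every
pseudo-rotation of $\CP^n$, i.e., a Hamiltonian diffeomorphism with
exactly $n+1$ periodic points; \cite[Thm.\ 5.1]{GG:PR}. This class
contains maps with complicated dynamics, such as the ergodic maps of
\cite{AK}. The converse problem, whether $\CP^n$ carries approximate
identities other than pseudo-rotations, is raised in \cite[Sect.\
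3]{GG:AI}. Since a rotation can have non-isolated periodic points, the
problem has to be read either homologically or for non-degenerate maps.
We solve it in both readings. (Its counterpart for symplectically
aspherical manifolds goes back to Polterovich, \cite{Po}, and is not our
subject here.)

Earlier lower bounds on $\gamma(\varphi^k)$ are of three kinds. The
first uses hyperbolicity. In this way \c{C}ineli, Ginzburg and G\"urel
proved that $\inf_k\gamma(\varphi^k)>0$ for a $C^\infty$-generic
$\varphi$, and for surface maps of positive entropy; \cite{CGG}. The
second uses Smith theory and applies to special iterations, such as the
prime ones; see \cite{Sh:HS} and the account in \cite[Sect.\ 1]{AS}.
The third uses invariant sets. Along these lines Alizadeh and Shelukhin
recently ruled out non-trivial approximate identities on surfaces of
positive genus, and treated the flows of functions of the moment map on
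monotone toric manifolds; \cite{AS}. The one closed surface not covered
by their work is the sphere. They ask whether
$\inf_k\gamma(\varphi^k)>0$ for a map of $S^2$ which has infinite order,
zero entropy and at least three periodic points. Theorem
\ref{thm:sphere} answers this question affirmatively, for $\gamma$ with
rational coefficients.

Our use of large primes and of the mean index follows the work of Ginzburg, G\"urel and
Macarini on the contact Conley conjecture, \cite{GGM}, which in turn
builds on \cite{SZ}. There the order of iteration is replaced by a
homotopy class, this class is taken to be a large prime multiple of the
fiber, and the mean index shows that a fixed finite collection of orbits
cannot account for the homology. Here the order of iteration is the
degree of a circle-valued map on the domain of the Floer equation. A
degree can be changed locally, at a puncture, and a change by $k$ costs
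only $\gamma(\varphi^k)$. For a large prime $p\equiv 1\pmod{k}$, this
lets us descend from $\varphi^p$ to $\varphi$ without losing the
$\Z_p$-symmetry. Smith theory, \cite{Se,Sh:HZ,ShZ}, turns a finite bar of
$\varphi$ into an equivariant bar of $\varphi^p$ which is $p$ times
longer. We show that the finitely many fixed points of $\varphi$ cannot
account for it unless $\gamma(\varphi^k)$ is large.

\section{Main results}
\label{sec:results}

\subsection{Boundary depth and the spectral norm of the iterates}
\label{sec:main}
Throughout the paper, $(M^{2n},\omega)$ is a closed connected symplectic
manifold which is \emph{monotone} in the sense that
$$
[\omega]=\lambda\, c_1(TM)\ \textrm{ in } \Ho^2(M;\R)\ \textrm{ for some }
\lambda>0 .
$$
Denote by $\varphi_H$ the time-one map of a Hamiltonian $H$, by
$\bar{H}$ the Hamiltonian generating the inverse flow, and by $c(H)$ the
spectral invariant of the fundamental class. The spectral norm is
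$$
\gamma(\varphi)=\inf\big\{c(H)+c(\bar{H})\mid \varphi_H=\varphi\big\}.
$$
It is non-degenerate and does not exceed the Hofer norm; \cite{Oh}. The
\emph{boundary depth} $\beta(\varphi)$ is the length of the longest
finite bar in the Floer complex of contractible orbits, and zero if there
is no such bar; see \cite{Us} and Section \ref{sec:bars}. Unless another
field is indicated, both invariants are taken over $\Q$.

\begin{Theorem}
\label{thm:main}
For every Hamiltonian diffeomorphism $\varphi=\varphi_H$ of $M$ there is
a constant $C$, depending only on $M$ and on an upper bound for the
$C^2$-norm of $H$, such that
$$
\beta(\varphi)\leq C\,\gamma(\varphi^k)\quad\textrm{for all } k\geq 1 .
$$
In particular, if $\varphi$ is an approximate identity, then
$\beta(\varphi^l)=0$ for all $l\geq 1$.
\end{Theorem}

The second assertion follows from the first, applied to $\varphi^l$,
because $\gamma(\varphi^{lk})\leq l\gamma(\varphi^k)$.

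When the fixed points are isolated, the sum of the dimensions of their
local Floer homology groups exceeds $\dim\Ho_*(M;\Q)$ by twice the
number of finite bars; \cite{Sh:HZ}. Hence we have

\begin{Corollary}
\label{cor:count}
Let $\varphi$ be an approximate identity such that $\varphi^l$ has
finitely many fixed points. Then
$$
\sum_x\dim\HF^{\mathrm{loc}}(\varphi^l,x;\Q)=\dim\Ho_*(M;\Q),
$$
where $x$ runs over the contractible fixed points of $\varphi^l$. In
particular, if a non-degenerate map has more than $\dim\Ho_*(M;\Q)$
contractible fixed points, then its iterates are bounded away from the
identity, both in the spectral norm and in Hofer's metric.
\end{Corollary}

Recall that $\varphi$ is \emph{strongly non-degenerate} when all its
iterates are non-degenerate.

\begin{Corollary}
\label{cor:CPn}
A strongly non-degenerate Hamiltonian diffeomorphism of $\CP^n$ is an
approximate identity if and only if it has exactly $n+1$ periodic
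points.
\end{Corollary}

Indeed, by Corollary \ref{cor:count}, every iterate of such an
approximate identity has $n+1$ fixed points, and these must be the fixed
points of the map itself. The converse is \cite[Thm.\ 5.1]{GG:PR}. (The
ground field is immaterial there, since the Floer complex has at most
one generator in each degree.)

\subsection{Discussion: the role of the assumptions}
\label{sec:discussion}
Monotonicity is used in two ways. It keeps all moduli spaces within the
scope of classical Floer theory. It also ties the index of an orbit to
its action (Lemma \ref{lemma:index}), and for this we need the identity
$[\omega]=\lambda c_1(TM)$ in cohomology, and not only on $\pi_2(M)$.

The proof is carried out over $\F_p$, with $k$ fixed and $p\to\infty$.
For this reason the arithmetic of $k$ plays no role. For the same reason
we obtain the theorem over $\Q$, and make no claim about the spectral
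norm over a fixed finite field.

Finally, the conclusion of Theorem \ref{thm:main} is homological. When
$n\geq 2$, it says nothing about periodic points with zero local Floer
homology.

\subsection{Application: the two-sphere}
\label{sec:sphere}
In dimension two the last limitation disappears.

\begin{Theorem}
\label{thm:sphere}
A Hamiltonian diffeomorphism of $S^2$ is an approximate identity if and
only if it has finite order or exactly two periodic points.
\end{Theorem}

Thus the iterates of every other Hamiltonian diffeomorphism of $S^2$ stay
a definite distance from the identity, in the spectral norm and in
Hofer's metric. The periodic points are not required to be isolated. The
proof is given in Section \ref{sec:pf-sphere}.

\section{Preliminaries: Floer homology}
\label{sec:prelim}
In this section we fix our conventions and state the known results used
in the proofs.

\subsection{Generalities: complexes, bars and indices}
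\label{sec:bars}
For a field $\K$, let $\Lambda$ be the field of series
$\sum a_iT^{b_i}$ with $a_i\in\K$ and real exponents $b_i\to\infty$. The
valuation of a series is its least exponent, and $\Lambda_0$ is the
subring where the valuation is non-negative. By a \emph{complex} we mean
a free $\Z_2$-graded $\Lambda_0$-module of finite rank with a
differential $d$. The non-zero entries of the Smith normal form of $d$
are $T^{b_1},\ldots,T^{b_r}$, where $r$ is the rank of $d$. We call the
numbers $b_i\geq 0$ the \emph{bars}. The homology is the sum of a free
module and the modules $\Lambda_0/T^{b_i}$. Set $\beta=\max b_i$ and
$\beta_{\mathrm{tot}}=\sum b_i$. Thus $\beta$ is the least $b\geq 0$
such that $T^b$ kills the torsion of the homology. We will use three
elementary facts.
\begin{itemize}
\item[(B1)] The sum $\beta_{\mathrm{tot}}$ is the least valuation of an
  $r\times r$ minor of $d$.
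\item[(B2)] The bars smaller than $e$, with their multiplicities, depend
  only on $d$ modulo $T^e$.
\item[(B3)] If two differentials are related by $d'=Q^{-1}dQ$, where $Q$
  is diagonal with entries $T^{w_i}$, then
  $\beta(d)\leq\beta(d')+\max w_i-\min w_i$.
\end{itemize}
To see (B3), normalize $Q$ so that $\min w_i=0$, and set $w=\max w_i$.
If $y$ is defined over $\Lambda_0$ and is $d$-exact over $\Lambda$, then
$T^wQ^{-1}y$ has the same properties for $d'$. Hence
$T^{\beta(d')+w}Q^{-1}y=d'x$ with $x$ defined over $\Lambda_0$, i.e.,
$T^{\beta(d')+w}y=d(Qx)$.

Let now $H$ be one-periodic in time and $\varphi=\varphi_H$. We write
$H^{\natural l}$ for $H$ regarded as an $l$-periodic Hamiltonian. The
action of a periodic orbit $x$ with capping $v$ is
$\CA(x)=\int H_t(x(t))\,dt-\int_v\omega$. The Conley--Zehnder index $\mu$
is normalized to be $n$ at a maximum with small Hessian. It is related to
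the mean index $\Delta$ by $|\mu-\Delta|\leq n$; \cite{SZ}. Attaching a
sphere $A$ to $v$ changes $\CA$ by $-\omega(A)$ and both indices by
$-2c_1(A)$.

For a non-degenerate $H$, the complex $\CF(H)$ is generated by the
contractible one-periodic orbits, and a Floer trajectory of energy $E$
is counted with weight $T^E$. Its bars depend only on $\varphi$. The
invariant $\beta$ is Lipschitz in Hofer's metric, is defined for all
$\varphi$ by continuity, and does not exceed the Hofer norm; \cite{Us}.
The complex is defined over $\Z$, and in each degree there are only
finitely many capped orbits. Therefore, for a fixed non-degenerate
Hamiltonian, the bars and the spectral invariant $c$ over $\F_p$ agree
with those over $\Q$ for all large primes $p$.

The next statement is the interleaving argument of Kislev and Shelukhin,
\cite{KS}, which applies over any field. A chain is called \emph{even}
if its index is congruent to $n$ modulo $2$.

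\begin{Proposition}[\cite{KS}]
\label{prop:KS}
Let $\varphi$ be strongly non-degenerate and
$\gamma(\varphi^k;\K)<\eps$. Then $\beta(\varphi^k;\K)<\eps$.
Furthermore, there is an even cycle $\eta\in\CF(H^{\natural k})$ such
that for every $l\geq 1$ the pair-of-pants product with $\eta$,
$$
\CF(H^{\natural l})\to\CF(H^{\natural (l+k)}),
$$
induces a map in homology whose kernel and cokernel are killed by
$T^\eps$.
\end{Proposition}

Here $\eta$ is obtained from a Hamiltonian $G$ generating $\varphi^k$
with $c(G)+c(\bar{G})<\eps$. It represents $T^{c(G)}[M]$, and its product
with the analogous cycle for $\bar{G}$ acts as $T^{c(G)+c(\bar{G})}$.
Over $\Lambda_0$ the complexes and the products depend only on the
time-one maps, and so the flow of $G$ need not be homotopic to that of
$H^{\natural k}$; cf.\ \cite{Se:pi1}.

The difference $\CA-\lambda\Delta/2$ is independent of the capping. This
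is the augmented action of \cite{GG:gaps}.

\begin{Lemma}
\label{lemma:index}
There is a constant $C_H$, depending only on $M$ and on an upper bound
for the $C^2$-norm of $H$, such that
$|\CA(x)-\lambda\Delta(x)/2|\leq C_H\, l$ for every contractible
$l$-periodic orbit $x$.
\end{Lemma}

\begin{proof}
Choose a unitary connection on $TM$ whose first Chern form is
$\omega/\lambda$. Trivialize $TM$ along $x$ by parallel transport, and
close this trivialization up by a path of bounded length in
$\mathrm{U}(n)$. In the resulting trivialization the linearized flow has
bounded coefficients, and hence its mean index is $O(l)$. By the
Chern--Weil formula, passing to the trivialization given by a capping $v$
changes the mean index by $-(2/\lambda)\int_v\omega+O(1)$. Thus
$\lambda\Delta(x)/2=-\int_v\omega+O(l)$, which is $\CA(x)+O(l)$.
\end{proof}

\subsection{The order of iteration as a degree}
\label{sec:degree}
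Assume that $\varphi$ is strongly non-degenerate. Let $\Sigma$ be a
sphere with several input cylindrical ends and one output end, and let
$\vt\colon\Sigma\to\R/\Z$ be a map which on each end depends only on the
angular variable $t$. Consider the Floer equation on $\Sigma$ associated
with the Hamiltonian-valued one-form $H_{\vt}\,d\vt$. On an end where
$\vt$ has degree $l\geq 1$, the Hamiltonian $\vt'(t)H_{\vt(t)}$ is a
reparametrization of $H^{\natural l}$.

The form $H_\vt\, d\vt$ is pulled back from the circle, and hence has
zero curvature. It follows that the energy of a solution is
\begin{equation}
\label{eq:energy}
E=\sum_{\textrm{inputs}}\CA-\CA(\textrm{output}),
\end{equation}
where the capping of the output is induced by those of the inputs.
Counting rigid solutions with weights $T^E$, we obtain a chain map
\emph{over $\Lambda_0$}. A deformation of $(\Sigma,\vt)$ which is constant
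on the ends, in their cylindrical coordinates, gives a chain homotopy
over $\Lambda_0$, and gluing corresponds to composition up to such a
homotopy. When $\Sigma$ is a cylinder, the map is a homotopy equivalence.
It is then an isomorphism, because Floer differentials vanish modulo the
maximal ideal of $\Lambda_0$.

\begin{Remark}
\label{rmk:perturb}
Solutions of zero energy cannot always be made regular by varying the
almost complex structure. As in \cite{Se,ShZ}, we allow a small
Hamiltonian perturbation and keep the weights \eqref{eq:energy}. By
monotonicity, for given ends the right-hand side of \eqref{eq:energy}
takes values in a closed discrete subset of $\R$. Hence it is still
non-negative when the curvature of the perturbation is small enough. We
always assume this.
\end{Remark}

\subsection{The Tate complex}
\label{sec:tate}
Let $p$ be an odd prime. We recall the equivariant Floer complex of
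$H^{\natural p}$, following \cite{Se,Sh:HZ,ShZ} but with homological
conventions. The sphere $S^\infty$ carries a free $\Z_p$-action and an
invariant Morse function whose critical points of index $i$ form one
orbit, $\Z_p\cdot Z_i$. The shift of coordinates sends $Z_i$ to
$Z_{i+2}$. One takes a family of almost complex structures, parametrized
by $S^\infty$ and $t\in\R/p\Z$, which is shift-invariant and equivariant
for the rotation $t\mapsto t+1$. Then one counts pairs formed by a
gradient line in $S^\infty$ and a solution of the Floer equation with the
almost complex structure varying along this line.

Writing $u^j\theta^\alpha$ for the orbit of $Z_{2j+\alpha}$, where
$\alpha=0,1$, we obtain the \emph{Tate complex}
$$
E=\CF(H^{\natural p})\otimes\langle 1,\theta\rangle,
\qquad d=d_0+d_1+d_2+\cdots,
$$
over $\Lambda_0$ with $\K=\F_p((u))$. The term $d_o$ has \emph{order}
$o$, i.e., it raises $2j+\alpha$ by $o$, and $d_0$ is the Floer
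differential. If $d_o$ connects a capped orbit $x$ to a capped orbit $y$,
then
\begin{equation}
\label{eq:dim}
\mu(y)=\mu(x)+o-1 .
\end{equation}
Since the action does not increase, only finitely many $d_o$ are
non-zero. The following theorem is the main step in the proof of the
Smith inequality for barcodes in \cite{Sh:HZ}. It rests on the
equivariant pair-of-pants product of \cite{Se,ShZ}.

\begin{Theorem}[\cite{Sh:HZ}]
\label{thm:tate}
The homology of $E$ over $\Lambda$ has dimension $2\dim\Ho_*(M;\F_p)$.
The positive bars of $E$ are the numbers $p\,b_i$, each taken twice,
where $b_i$ are the bars of $\CF(H)$ over $\F_p$. In particular,
$\beta(E)=p\,\beta(\varphi;\F_p)$.
\end{Theorem}

For $\delta>0$, denote by $E^\delta$ the same module with the differential
$$
d^\delta=\sum_o T^{o\delta}d_o .
$$
The proof of Theorem \ref{thm:main} amounts to estimating
$\beta(E^\delta)$ from below and from above.

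\section{Proofs of the main results}
\label{sec:proofs}
In Sections \ref{sec:lower}--\ref{sec:upper} the map $\varphi=\varphi_H$
is strongly non-degenerate, $p$ is an odd prime, and all Floer complexes
are taken in characteristic $p$.

\subsection{The lower bound}
\label{sec:lower}

\begin{Lemma}
\label{lemma:lower}
Assume that $\kappa:=2\delta/\lambda<1$. Then the homology of $E^\delta$
over $\Lambda$ has dimension $2\dim\Ho_*(M;\F_p)$, and
$$
\beta(E^\delta)\geq(1-\kappa)\,p\,\beta(\varphi;\F_p)
-\kappa\,(2C_Hp+\lambda n).
$$
\end{Lemma}

\begin{proof}
Set $w=\CA-\lambda\mu/2$. This function of a $p$-periodic orbit is
independent of the capping, and $\max w-\min w\leq 2C_Hp+\lambda n$ by
Lemma \ref{lemma:index}. Consider a term of $d_o$ from $x$ to $y$, with
weight $T^e$. By \eqref{eq:dim}, we have $e=w(x)-w(y)-\lambda(o-1)/2$,
and hence
$$
e+o\delta=\delta+(1-\kappa)e+\kappa\big(w(x)-w(y)\big).
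$$
In other words, $d^\delta=Q^{-1}\,T^\delta\Phi(d)\,Q$, where $\Phi$ is the
automorphism $T\mapsto T^{1-\kappa}$ of $\Lambda$ and $Q$ is diagonal with
entries $T^{\kappa w(x)}$. Thus $d^\delta$ and $d$ have the same rank.
Moreover, $\beta(T^\delta\Phi(d))\geq(1-\kappa)\beta(E)$. It remains to
apply (B3) and Theorem \ref{thm:tate}.
\end{proof}

\subsection{The cube of iterations}
\label{sec:cube}
From now on we fix $k\geq 1$ and assume that
\begin{equation}
\label{eq:setting}
\gamma(\varphi^k;\F_p)<\eps\quad\textrm{and}\quad p\equiv 1\pmod{2k}.
\end{equation}
Then $a=(p-1)/k$ is even and $0<a<p$. Let $\eta$ be the cycle from
Proposition \ref{prop:KS}.

Let $V_j$ be the $j$-th exterior power of the regular representation
$\F_p[\Z_p]$. It has a basis $e_S$ indexed by the subsets $S\subset\Z_p$
with $|S|=j$. The Koszul differential
$\p_V e_S=\sum_{i\in S}\pm e_{S\setminus i}$ is equivariant and exact.
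For $0<j<p$ the group $\Z_p$ permutes these subsets freely, and so $V_j$
is a free $\F_p[\Z_p]$-module.

\begin{Lemma}
\label{lemma:koszul}
There is a free submodule $V_a'\subset V_a$ such that the homology of
$$
V'=\big(V'_a\to V_{a-1}\to\cdots\to V_0\big)
$$
is one-dimensional and lies in degree $a$.
\end{Lemma}

\begin{proof}
Let $W$ be the kernel of $\p_V$ on $V_a$. Compare the exact sequence
$0\to W\to V_a\to\cdots\to V_1\to\F_p\to 0$ with the standard two-periodic
free resolution of $\F_p$. Since $a$ is even, Schanuel's lemma and the
Krull--Schmidt theorem give $W=\F_p\oplus P$ with $P$ free. Free
$\F_p[\Z_p]$-modules are injective. Hence $V_a=P\oplus V_a'$ for some
submodule $V'_a$, which is projective and therefore free. Then
$\p_V V'_a=\p_V V_a$ and $W\cap V'_a\cong W/P=\F_p$.
\end{proof}

Next we attach a Floer complex to every $S$ with $|S|\leq a$. Fix a
function $\rho$ on $[0,1]$ equal to $0$ near $0$ and to $1$ near $1$.
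Define $\vt_S\colon\R/p\Z\to\R/\Z$ on $[i,\,i+1]$ by
$$
\vt_S(t)=t-k\rho(t-i)\ \textrm{ if } i\in S,\qquad
\vt_S(t)=t\ \textrm{ if } i\notin S .
$$
This map has degree $p-k|S|\geq 1$. Let $C_S$ be the Floer complex of
$\vt_S'H_{\vt_S}$. In particular, $C_\emptyset=\CF(H^{\natural p})$. For
$S\neq\emptyset$ we choose a regular almost complex structure for one set
$S$ in each $\Z_p$-orbit, and transport it to the others by rotation. Set
$$
L_j=\bigoplus_{|S|=j}e_S\otimes C_S .
$$
For $1\leq j\leq a$, the generator $\sigma$ of $\Z_p$ acts on $L_j$ by a
chain map, and $L_j$ is a sum of complexes of the form
$\F_p[\Z_p]\otimes C_S$.

To connect these complexes, fix a map $\vt_*$ from the strip
$\R\times[0,1]$, punctured at $(0,1/2)$, to $\R/\Z$ such that
\begin{itemize}
\item $\vt_*(s,t)=t-k\rho(t)$ for $s\leq -1$;
\item $\vt_*(s,t)=t$ for $s\geq 1$ and near the boundary of the strip;
\item $\vt_*$ is $k$ times the angular coordinate near the puncture.
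\end{itemize}
Such a map exists because the degrees match. For $S'\subset S$ and real
numbers $s_i$, where $i\in S\setminus S'$, puncture the cylinder
$\R\times\R/p\Z$ at the points $(s_i,\,i+1/2)$. Define $\vt$ on the
$i$-th strip by
\begin{equation}
\label{eq:theta}
\vt(s,t)=\vt_*(s-s_i,\,t-i)\ \textrm{ if } i\in S\setminus S',\qquad
\vt(s,t)=\vt_S(t)\ \textrm{ otherwise.}
\end{equation}
Then $\vt=\vt_S$ at the input $s\to-\infty$ and $\vt=\vt_{S'}$ at the
output $s\to+\infty$. Each puncture is an additional input of degree $k$,
and we always insert the cycle $\eta$ there. For $S'=S\setminus i$ and
$s_i=0$ we obtain a chain map $m_{S,i}\colon C_S\to C_{S\setminus i}$.

\begin{Proposition}
\label{prop:cube}
There is a differential $\sum_{o,r\geq 0} d_{o,r}$ on
$$
\bE=\big(L_0\oplus\cdots\oplus L_a\big)\otimes\langle 1,\theta\rangle ,
$$
where $d_{o,r}$ has order $o$ and lowers $j$ by $r$. Its entries are
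polynomials in $u$ whose coefficients lie in the ring $\Lambda_0$ over
$\F_p$. With the usual Koszul signs, it has the following properties.
\begin{itemize}
\item[(a)] The subcomplex $L_0\otimes\langle 1,\theta\rangle$ is $E$.
\item[(b)] For $j\geq 1$, the part with $r=0$ is the sum of the Floer
  differential of $L_j$ and the maps $x\mapsto(1-\sigma)x\,\theta$ and
  $x\theta\mapsto u(1+\sigma+\cdots+\sigma^{p-1})x$.
\item[(c)] We have $d_{0,r}=D_r\otimes\id$, where $D_0$ is the Floer
  differential and
  $D_1(e_S\otimes x)=\sum_{i\in S}\pm e_{S\setminus i}\otimes m_{S,i}(x)$,
  with the same signs as in $\p_V$.
\end{itemize}
\end{Proposition}

\begin{proof}
We combine the construction of Section \ref{sec:tate} with the standard
construction of cubes of Floer complexes; cf.\ \cite{AbS,Va}. Fix a flow
on $[0,1]$ running from $1$ to $0$, and consider the product flow on
$B=S^\infty\times[0,1]^{\Z_p}$. The group $\Z_p$ acts on $B$ freely. A
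rest point is a pair formed by a critical point in $S^\infty$ and a
vertex $S$ of the cube. A trajectory from a rest point over $S$ to one
over $S'\subset S$ is a gradient line in $S^\infty$ together with the
times $s_i$, $i\in S\setminus S'$, at which the $i$-th coordinate equals
$1/2$. Thus it determines a punctured cylinder and a map
\eqref{eq:theta}. These depend on the trajectory equivariantly, and
compatibly with translation and breaking.

We choose the almost complex structures, and the perturbations from
Remark \ref{rmk:perturb}, to be equivariant and shift-invariant. The
perturbations are supported in annuli around the punctures. Over the
vertex $\emptyset$ we use the data defining $E$. Over a vertex
$S\neq\emptyset$ we use the data defining $C_S$, independently of the
point of $S^\infty$. Over all points $Z_i$ we use the same data. These
prescribed data are regular over the vertices, and since the action on
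$B$ is free, a generic extension is regular.

The differential counts rigid pairs (trajectory, solution) up to
translation, with $\eta$ inserted at all punctures and with the weights
\eqref{eq:energy}. These weights are non-negative. By monotonicity this
bounds the order of a non-zero term, and so the entries are polynomial
in $u$.

Consider the ends of a one-dimensional moduli space. A sphere bubble
would lower the index by at least two, which is impossible by regularity.
The punctures lie on different lines $t=i+1/2$, and hence never collide.
The breakings at a puncture cancel, since $\eta$ is a cycle. The remaining
ends are the breakings along the cylinder, and they show that the
differential squares to zero. As $\eta$ is even, the punctures contribute
no signs. Thus the signs are those of the Floer operations combined with
those of the Morse complex of $B$, and on the cube the latter are the
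signs of $\p_V$.

Properties (a) and (c) hold by the choice of the data. In the setting of
(b), the equation does not depend on the gradient line. Hence in a rigid
pair either the gradient line or the Floer trajectory is constant, and we
obtain the sum of the Floer differential and the Morse differential of
$S^\infty$.
\end{proof}

We will need nothing about the higher terms beyond their existence. The
maps $m_{S,i}$, however, have to be compared with each other. Let $C_j$ be
the Floer complex associated with the linear map $t\mapsto(p-kj)t/p$. This
is $\CF(H^{\natural(p-kj)})$, and in particular $C_a=\CF(H)$.

\begin{Lemma}
\label{lemma:edges}
There are isomorphisms of complexes $\iota_S\colon C_S\to C_{|S|}$ with
the following properties.
\begin{itemize}
\item[(i)] Under the resulting identification $L_a=V_a\otimes\CF(H)$, the
  group $\Z_p$ acts only on the first factor.
\item[(ii)] Let $m_j\colon C_j\to C_{j-1}$ be the product with $\eta$. For
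  $|S|=j$ and $i\in S$, the map
  $T^\eps\big(\iota_{S\setminus i}\,m_{S,i}\,\iota_S^{-1}-m_j\big)$ is
  null-homotopic over $\Lambda_0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let us first define $\iota_S$, as in Section \ref{sec:degree}, by a
homotopy from $\vt_S$ to the linear map which vanishes at $t=0$. Up to
homotopy, $\iota_{S\setminus i}\,m_{S,i}\,\iota_S^{-1}$ is then given by a
cylinder with one puncture and a map $\vt$ which is linear on all three
ends and vanishes on the line $t=0$. The product $m_j$ is given by a map
$\vt^0$ of the same kind. Moving the puncture in the complement of this
line, we may assume that the two surfaces coincide.

The difference $\vt-\vt^0$ vanishes on all ends, and so it lifts to a real
function. We take the lift which is zero on the line $t=0$ and on the two
ends of the cylinder. Near the puncture it is equal to some integer $b$.
By linear interpolation, $\vt$ is homotopic relative to the ends to
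$\vt^0+b\chi$, where $\chi$ is a radial cut-off function at the puncture.
Hence our map is homotopic over $\Lambda_0$ to the product with a cycle
$\eta_b$, the image of $\eta$ under the cylinder map of $kt+b\chi(s)$. (This
cylinder map is a version of the loop rotation operator from \cite{PS}.)
The cycle $\eta_b$ is defined over $\Lambda_0$. It is homologous to $\eta$
over $\Lambda$, because any continuation map from a Hamiltonian to itself
induces the identity over $\Lambda$. Since $\beta(\varphi^k;\F_p)<\eps$,
the cycle $T^\eps(\eta_b-\eta)$ is exact over $\Lambda_0$. This proves
(ii).

To obtain (i), keep $\iota_S$ for one set $S$ in each orbit with $|S|=a$,
and define the remaining isomorphisms by rotation. It suffices to check
that the new maps are homotopic to the old ones over $\Lambda_0$, for then
(ii) still holds. The old and the new map come from circle-valued maps on
the cylinder which agree on the input end and have the form
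$t/p+\mathrm{const}$ on the output end. Since the degree is one, in both
cases the origin of the angular coordinate on the output end is the unique
zero of this map. The linear interpolation, with the origin following the
zero, gives the required homotopy.
\end{proof}

\subsection{The upper bound}
\label{sec:upper}

\begin{Proposition}
\label{prop:upper}
Assume \eqref{eq:setting}, and let $\delta=8\eps<\lambda/2$. Then
$$
\beta(E^\delta)\leq (a+1)\delta+2\beta_{\mathrm{tot}}(\CF(H)).
$$
\end{Proposition}

\begin{proof}
Equip $\bE$ with the differential $\sum T^{o\delta+5\eps r}d_{o,r}$. Its
square is zero, because the identity $(\sum d_{o,r})^2=0$ holds separately
in each bidegree. Identify $L_j$ with $V_j\otimes C_j$ by Lemma
\ref{lemma:edges}. Let $\bE'\subset\bE$ be obtained by replacing $V_a$
with $V'_a$. By Proposition \ref{prop:cube}(b) and Lemma
\ref{lemma:edges}(i), this is a subcomplex, and it contains $E^\delta$ as
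a subcomplex.

\smallskip
\emph{Step 1: The quotient.} The complex $\bE'/E^\delta$ has a filtration
with $a$ graded pieces, indexed by $j=1,\ldots,a$. Each piece is a direct
sum of tensor products of a Floer complex with
$\F_p[\Z_p]\otimes\langle 1,\theta\rangle$. The differential of the latter
factor is $T^\delta$ times the two-periodic differential from Proposition
\ref{prop:cube}(b), which is contractible over $\K$. Hence $T^\delta$ is
null-homotopic on each piece, and $T^{a\delta}$ kills the homology of
$\bE'/E^\delta$. By the long exact sequence,
\begin{equation}
\label{eq:step1}
\beta(E^\delta)\leq\beta(\bE')+a\delta .
\end{equation}
Furthermore, by Lemma \ref{lemma:lower}, the homology of $\bE'$ over
$\Lambda$ has dimension $2\dim\Ho_*(M;\F_p)$.

\smallskip
\emph{Step 2: The differential modulo $T^{8\eps}$.} By Lemma
\ref{lemma:edges}(ii),
$$
D_1=\p_V\otimes m+D_0h-hD_0,
$$
where $m$ stands for the maps $m_j$, the operator $h$ lowers $j$ by one and
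does not involve $u$, and $T^\eps h$ is defined over $\Lambda_0$. Therefore,
$g=1+T^{5\eps}h$ is an automorphism of the $\Lambda_0$-module $\bE'$.
Conjugate the differential by $g$. Its part of order zero becomes
$$
D'=D_0+T^{5\eps}\,\p_V\otimes m+\sum_{r\geq 2}D'_r,
$$
where $D'_r$ lowers $j$ by $r$ and is divisible by $T^{4\eps r}$. The terms
of positive order are still divisible by $T^\delta=T^{8\eps}$. Thus, modulo
$T^{8\eps}$, the complex $\bE'$ is the sum of two copies of a model complex
with the differential $D_0+T^{5\eps}\p_V\otimes m$.

As a complex of vector spaces, $V'$ is the sum of a line in degree $a$ and
of acyclic complexes $\F_p\to\F_p$. Accordingly, the model is the sum of
$\CF(H)$ and of cones of the maps $T^{5\eps}m_j$. The homology of the cone
of $m_j$ is killed by $T^{2\eps}$, by Proposition \ref{prop:KS}. On the cone
of $T^{5\eps}\id$, the multiplication by $T^{5\eps}$ is null-homotopic. By
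the exact triangle for the cone of a composition, $T^{7\eps}$ kills the
homology of the cone of $T^{5\eps}m_j$. So these cones are acyclic over
$\Lambda$, and their bars do not exceed $7\eps$.

\smallskip
\emph{Step 3: Counting the bars.} Let $\bA$ be the module underlying the
sum of all these cones. It is a subcomplex for $D'$, and the quotient is
$\CF(H)$. By (B2), the bars of $(\bA,D')$ smaller than $8\eps$ are exactly
the bars of the cones. Their number is half the rank of $\bA$. Hence $\bA$
has no other bars and is acyclic over $\Lambda$.

Set $u=0$ in the matrix of the differential of $\bE'$. The matrix becomes
block triangular. Up to sign, its four diagonal blocks are two copies of the
differential of $\bA$ and two copies of the differential of $\CF(H)$. By
the last assertion of Step 1, the rank of the differential of $\bE'$ is
equal to the sum of the ranks of these blocks. In each block choose a
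non-zero minor of maximal size and least valuation. Together, their rows and
columns give a minor for $\bE'$ whose size is the rank. This minor is a
polynomial in $u$, and its valuation is at most that of its constant term,
which is the product of the four chosen minors. By (B1),
$$
\beta_{\mathrm{tot}}(\bE')\leq
2\beta_{\mathrm{tot}}(\bA)+2\beta_{\mathrm{tot}}(\CF(H)).
$$
(This is the comparison that underlies the Smith inequality in
\cite{Sh:HZ}.) On the other hand, by Step 2 and (B2), the bars of $\bE'$
include two copies of all bars of $\bA$. The sum of the remaining bars is
therefore at most $2\beta_{\mathrm{tot}}(\CF(H))$. We conclude that
$$
\beta(\bE')\leq\max\big\{7\eps,\ 2\beta_{\mathrm{tot}}(\CF(H))\big\},
$$
and the proposition follows from \eqref{eq:step1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{sec:pf-main}
Fix $k$. Both $\beta(\varphi)$ and $\gamma(\varphi^k)$ depend continuously
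on $H$, and strongly non-degenerate Hamiltonians are $C^\infty$-dense. Hence
we may assume that $\varphi$ is strongly non-degenerate. Pick
$\eps>\gamma(\varphi^k)$, and set $\delta=8\eps$ and
$\kappa=2\delta/\lambda$. We claim that
\begin{equation}
\label{eq:final}
\beta(\varphi)\leq\delta/k+\kappa\big(\beta(\varphi)+2C_H\big).
\end{equation}
This is obvious when $\kappa\geq 1$, so assume that $\kappa<1$.

By Dirichlet's theorem, there are arbitrarily large primes
$p\equiv 1\pmod{2k}$. When $p$ is large, $\gamma(\varphi^k;\F_p)<\eps$ and
the bars of $\CF(H)$ over $\F_p$ are the same as over $\Q$. By Lemma
\ref{lemma:lower} and Proposition \ref{prop:upper},
$$
(1-\kappa)\,p\,\beta(\varphi)-\kappa(2C_Hp+\lambda n)\leq
\Big(\frac{p-1}{k}+1\Big)\delta+2\beta_{\mathrm{tot}}(\CF(H)).
$$
The last term does not depend on $p$. Dividing by $p$ and letting
$p\to\infty$, we obtain \eqref{eq:final}.

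Finally, $\beta(\varphi)$ is bounded by the Hofer norm $\|H\|$. Letting
$\eps\to\gamma(\varphi^k)$, we arrive at the theorem with
$C=8+16(\|H\|+2C_H)/\lambda$. \hfill$\qed$

\subsection{Proof of Theorem \ref{thm:sphere}}
\label{sec:pf-sphere}
A map of finite order is obviously an approximate identity, and so is a map
with exactly two periodic points by \cite[Thm.\ 5.1]{GG:PR}. By Theorem
\ref{thm:main}, the converse reduces, after passing to an iterate, to the
following assertion: \emph{if $\psi$ has at least three fixed points and
$\beta(\psi^l)=0$ for all $l\geq 1$, then $\psi=\id$.}

Given an isotopy from $\id$ which fixes a point $x$, denote by
$\rho_x\in\R$ the rotation number of its linearization at $x$, measured with
respect to the orientation of $S^2$. The next lemma is a variant of the
twist argument from the symplectic proofs of Franks' theorem, \cite{BH,CKRTZ}.

\begin{Lemma}
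\label{lemma:twist}
Assume that $\beta(\psi^l)=0$ for all $l\geq 1$. Then $\rho_x+\rho_y=0$ for
every isotopy from $\id$ to $\psi$ which fixes two distinct points $x$ and
$y$.
\end{Lemma}

\begin{proof}
After a conjugation, $x$ and $y$ are the poles. The isotopy determines a
lift of $\psi$ to the universal covering of the annulus
$S^2\setminus\{x,y\}$, and the rotation numbers of this lift at the two ends
are $\rho_x$ and $-\rho_y$. Assume that they are different, say
$\rho_x<-\rho_y$. Choose $q$ so large that the interval
$(q\rho_x+3,\,-q\rho_y-3)$ contains two integers, and set $f=\psi^q$. For
such an integer $j$, let $N_j$ be the set of fixed points of $f$ in the
annulus with angular displacement $j$. The displacement is less than
$q\rho_x+2$ near $x$ and greater than $-q\rho_y-2$ near $y$. Hence $N_j$ is
compact, and open in the fixed point set of $f$.

Let us modify $f$ near the poles. Write $Df(x)=RP$, where $R$ is a rotation
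and $P$ is symmetric and positive. The germ $f^{-1}R$ extends to an
area-preserving map $g$ which is supported in a small disk around $x$ and has
angular displacement less than one. Indeed, $P^{-1}$ is generated by a
multiple of the product of two orthogonal coordinates, and any cut-off of
this Hamiltonian preserves the axes. The remaining germ is tangent to the
identity, and is cut off by means of a generating function in a $C^1$-small
way. Replace $f$ by $fg$, and do the same at $y$. The resulting map $f'$ is a
rigid rotation near both ends. Its fixed points with displacement $j$ still
form the set $N_j$, and $f'=f$ near $N_j$.

Extend $f'$ to $T^*S^1$ by these rotations. It is generated by a Hamiltonian
which is affine in the momentum at the two ends, with one slope smaller than
$j$ and the other greater than $j$. Its Floer homology in the class $j$ is
$\Ho_*(S^1)$, as one sees by deforming the Hamiltonian to a convex function
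of the momentum. Now take a small non-degenerate perturbation of $f$, and
perturb $f'$ near $N_j$ in the same way, with the same almost complex
structure there. Let $C$ be the resulting Floer complex on the sphere, and
$C^j$ the complex on $T^*S^1$ in the class $j$. The homology of $C^j$ has a
free summand of rank two.

There is $e>0$, independent of the perturbation once it is small, such that
a Floer trajectory of energy less than $e$ which has one end near $N_j$
stays near $N_j$. Indeed, along a trajectory of small energy the
$s$-derivative is uniformly small. Hence each of its loops is close to an
orbit of the unperturbed map, and by continuity all these orbits belong to
$N_j$. It follows that the complexes $C^j/T^e$, for our two values of $j$,
are disjoint direct summands of $C/T^e$. Thus the homology of $C/T^e$ has
$(\Lambda_0/T^e)^4$ as a direct summand.

On the other hand, $\beta(f)=0$, and so all bars of $C$ are smaller than
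$e/2$ when the perturbation is small. Since $\dim\Ho_*(S^2)=2$, the module
$T^{e/2}\Ho_*(C/T^e)$ is generated by two elements. By the previous
paragraph it needs at least four, which is a contradiction.
\end{proof}

Let us now prove the assertion. Any three fixed points $x$, $y$, $z$ of an
iterate $\psi^l$ are fixed by some smooth isotopy from $\id$ to $\psi^l$.
Applying Lemma \ref{lemma:twist} to the three pairs, we see that
$\rho_x=\rho_y=\rho_z=0$ for this isotopy.

Fix two fixed points $x$ and $y$ of $\psi$. Since there is a third one, there
is an isotopy $I$ from $\id$ to $\psi$ which fixes $x$ and $y$ and has
$\rho_x=\rho_y=0$. Let $H$ be a Hamiltonian generating $\psi$ whose flow is
homotopic to $I$. Consider any other fixed point $z$ of $\psi^l$, and an
isotopy $I'$ from $\id$ to $\psi^l$ fixing $x$, $y$ and $z$. The isotopies
$I'$ and $I^l$ differ by a loop of diffeomorphisms fixing $x$ and $y$. Such a
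loop is determined up to homotopy by its rotation number at $x$, and so $I'$
and $I^l$ are homotopic. Therefore, \emph{every periodic orbit of $H$ has a
capping with zero mean index}.

Fix an odd prime $p$, and let $\tilde{H}$ be a sufficiently small strongly
non-degenerate perturbation of $H$. Recapping changes the index by a multiple
of four. Hence, for $l=1$ and $l=p$, every $l$-periodic orbit of $\tilde{H}$
has a unique capping with $|\mu|\leq 1$, its mean index is close to zero, and
no capped orbit has index $\pm2$. The orbits with these preferred cappings
thus span a direct summand of the $\Z$-graded Floer complex. The homology of
this summand is spanned by $[S^2]$ and the class of a point. Denote the
spectral invariants of these two classes for $H^{\natural l}$ by $c_+(l)$ and
$c_-(l)$.

Let $\chi_l(\tau)$ be the sum of $(-1)^\mu$ over the preferred capped orbits
of $\tilde{H}^{\natural l}$ with action less than $\tau$. The $p$-th iterate
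of a preferred capping is preferred, since its mean index is close to zero.
An odd iteration preserves the parity of $\mu$. The non-iterated $p$-periodic
orbits come in groups of $p$ with the same action and index. Hence (cf.\
\cite{CG})
$$
\chi_p(p\tau)\equiv\chi_1(\tau)\pmod p .
$$
Take $\tau$ such that $l\tau$ is outside the action spectrum of
$H^{\natural l}$ for $l=1$ and $l=p$. Such values are dense. Since
$\beta(\psi^l)=0$, no finite bar of $\tilde{H}^{\natural l}$ contains $l\tau$
when $\tilde{H}$ is close enough to $H$. Then $-\chi_l(l\tau)$ counts those
of the two numbers $c_\pm(l)$ which are smaller than $l\tau$. This count is
$0$, $1$ or $2$, and $p\geq 3$, so the congruence is an equality. It follows
that $c_\pm(p)=p\,c_\pm(1)$.

By \cite{EP}, the difference $c_+(l)-c_-(l)$ is non-negative, does not exceed
the area of $S^2$, and bounds $\gamma(\psi^l)$ from above. Letting
$p\to\infty$, we obtain $c_+(1)=c_-(1)$. Thus $\gamma(\psi)=0$ and
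$\psi=\id$. \hfill$\qed$

\end{document}
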